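\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newcommand\R{\mathbb R}
\newcommand\T{\mathbb T}
\newcommand\Z{\mathbb Z}
\newcommand\Pb{\mathbb P}
\newcommand\Qb{\mathbb Q}
\newcommand\E{\mathbb E}
\newcommand\F{\mathcal F}
\newcommand\G{\mathcal G}
\newcommand\Lc{\mathcal L}
\newcommand\eps{\varepsilon}
\newcommand\dv{\operatorname{div}}

\begin{document}

\title{An Onsager theorem for kinetic SDEs and non-uniqueness in law\\ from every initial point}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the kinetic system $dV=dL$, $dX=(V+F(t,X))\,dt$, driven by a symmetric $\alpha$-stable process, at and below the H\"older exponent $1/(1+\alpha)$ above which its law is unique. The known counterexamples start from one exceptional point. For Brownian noise and divergence-free drifts in dimension $d\ge2$ we prove an Onsager-type theorem. If $F$ is $1/3$-H\"older, with any norm, then the Kolmogorov equation has a unique energy solution, and the energy balance holds. There is a drift, H\"older of every order below $1/3$, for which uniqueness in law fails from \emph{every} initial point, bounded energy solutions are not unique, and dissipation is anomalous. For $d\ge3$, non-uniqueness in law occurs with a time-independent drift. Without the divergence condition, the exponent $1/(1+\alpha)$ is sharp from every initial point for all $\alpha\in(1,2]$ and $d\ge2$. The positive result rests on a two-point identity. The main counterexample is a cascade of shear pulses that scans the plane of velocities.
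\end{abstract}

\section{Introduction}

Our subject is uniqueness for the degenerate system
\begin{equation}\label{sde}
dV_t=dL_t,\qquad dX_t=\big(V_t+F(t,X_t)\big)\,dt,\qquad t\in[0,T],
\end{equation}
where
\begin{itemize}
\item $L$ is a $d$-dimensional rotationally invariant $\alpha$-stable process with $\alpha\in(1,2]$; for $\alpha=2$ it is a standard Brownian motion, also written $W$;
\item $F:[0,T]\times\R^d\to\R^d$ is bounded, measurable, and uniformly continuous in $x$, uniformly in $t$.
\end{itemize}
If $\alpha=2$ and $\dv F=0$, the associated forward equation is the case $\kappa=0$ of
\begin{equation}\label{pde}
\Lc f:=\partial_tf+(v+F(t,x))\cdot\nabla_xf-\tfrac12\Delta_vf=\tfrac\kappa2\Delta_xf,\qquad f(0)=f_0 .
\end{equation}

In time $t$ the noise moves $X$ by about $t^{1+1/\alpha}$, while a $\beta$-H\"older drift can separate two trajectories by $t^{1/(1-\beta)}$. The two effects balance at $\beta=1/(1+\alpha)$. Above this exponent the law of the solution is unique. Below it, uniqueness fails for a particle placed at rest at the origin in the Peano field $\operatorname{sgn}(x)|x|^\beta$.

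That example does not tell whether the threshold belongs to the equation or only to one starting point. In kinetic theory the initial data are densities, and the fields are often incompressible. Moreover, a particle with a generic velocity crosses the small scales of $F$ quickly and averages them out, so one expects a lower threshold for generic data. We show that this expectation is correct for $d=1$ and wrong for every $d\ge2$. In the Brownian incompressible case we find the exact threshold for \eqref{pde}, endpoint included.

\subsection{Uniqueness for kinetic-type SDEs: state of the art}

Uniqueness in law for $\beta>1/(1+\alpha)$, and the Peano counterexample, are due to Chaudru de Raynal \cite{C18} for $\alpha=2$ and to Marino and Menozzi \cite{MM} for $\alpha<2$. Chains of equations are treated in \cite{CM,MM}. Pathwise uniqueness for $\beta>(1+\alpha/2)/(1+\alpha)$ was proved in \cite{C17,HWZ}. Lucertini, Menozzi and Pagliarani \cite{LMP} lowered this exponent to $1/(1+\alpha)$ for $d=1$, and for Peano-like drifts with Brownian noise in any dimension.

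Averaging over the velocity does improve some thresholds. For the Langevin equation with a force $b(x)$, Chen and Hao \cite{CH} used it to lower the exponent for pathwise uniqueness from $2/3$ to $1/2$. See \cite{CHR} for the uniqueness threshold of random H\"older fields. A divergence condition also helps: Chen and Ren \cite{CR} treat supercritical kinetic drifts which act on $v$ and are divergence-free in $v$.

In the negative direction, Hess-Childs and Rowan \cite{HR} constructed random divergence-free fields, of any H\"older order below $1/2$, for which the equation driven by a given Lipschitz path has several trajectories. This applies to the path $\int_0^\cdot V_s\,ds$. It concerns trajectories rather than laws, and it includes exponents for which the law of \eqref{sde} is unique. For non-degenerate noise and unbounded divergence-free drifts, non-uniqueness results can be found in \cite{LR,MS}.

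For the Euler equations, Onsager's conjecture says that energy is conserved above H\"older exponent $1/3$ \cite{CET} and need not be conserved below it \cite{Is}. For passive scalars, H\"older fields with anomalous dissipation were built in \cite{DEIJ,CCS,EL,AV}. Cascades through infinitely many scales as a source of non-uniqueness go back to \cite{Aiz,Dep}. In these works there is no random velocity which carries the particle across the field and blurs its position.

\subsection{Main results and open problems}

We fix $T>0$ and put $\T=\R/2\pi\Z$.

\begin{notation}
$L^\infty_TC^\beta_b$ is the space of bounded measurable functions that are $\beta$-H\"older in $x$, uniformly in $t$. The symbols $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2=L^2(\T^d\times\R^d)$. The \emph{energy class} $\mathcal E$ consists of the weakly continuous maps $f:[0,T]\to L^2$ with $\int_0^T\|\nabla_vf\|^2dt<\infty$. An \emph{energy solution} is a function $f\in\mathcal E$ with $f(0)=f_0$ and $\Lc f=0$ in distributions. For $\kappa>0$, $f^\kappa$ is the unique solution of \eqref{pde}; see Section \ref{s:reg}.
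\end{notation}

Incompressibility is expressed by the following hypothesis.
\begin{itemize}
\item[{[\bf Div]}] $F$ is $2\pi$-periodic in each space variable, and $\dv_xF=0$ in distributions.
\end{itemize}

\begin{theorem}\label{th:main}
Let $\alpha=2$ and $d\ge2$.
\begin{itemize}
\item[(i)] Let $F\in L^\infty_TC^{1/3}_b$ satisfy \emph{[{\bf Div}]}. For every $f_0\in L^2$ there is exactly one energy solution. It satisfies
\begin{equation}\label{energy}
\|f(t)\|^2+\int_0^t\|\nabla_vf\|^2ds=\|f_0\|^2,\qquad t\in[0,T].
\end{equation}
Moreover, $\kappa\int_0^T\|\nabla_xf^\kappa\|^2dt\to0$ as $\kappa\to0$.
\item[(ii)] There is a drift $F$ which satisfies \emph{[{\bf Div}]}, is $\beta$-H\"older in $(t,x)$ for every $\beta<1/3$, and has the following properties.
\begin{itemize}
\item[(a)] From every initial point, \eqref{sde} has two weak solutions with different laws. This also holds, with the same $F$, for every $\alpha\in(1,2)$.
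\item[(b)] Every bounded probability density $f_0$ is the initial value of two distinct energy solutions which are bounded probability densities at all times.
\item[(c)] For some $f_0\in C_c^\infty(\T^d\times\R^d)$ one has $\liminf_{\kappa\to0}\kappa\int_0^T\|\nabla_xf^\kappa\|^2dt>0$.
\end{itemize}
\end{itemize}
\end{theorem}

Thus energy solutions are unique for all divergence-free $\beta$-H\"older drifts if and only if $\beta\ge1/3$. In higher dimension, (a) does not need any dependence on time.

\begin{theorem}\label{th:aut}
Let $d\ge3$. There is a time-independent drift which satisfies \emph{[{\bf Div}]} and is $\beta$-H\"older for every $\beta<1/3$, such that uniqueness in law fails for every $\alpha\in(1,2]$, from every initial point, on every time interval.
\end{theorem}

For compressible drifts we reach the Peano exponent for every $\alpha$.

\begin{theorem}\label{th:comp}
Let $\alpha\in(1,2]$.
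\begin{itemize}
\item[(i)] Let $d=1$ and let $F$ be as in \eqref{sde}. For every $X_0\in\R$ and almost every $V_0\in\R$, pathwise uniqueness and uniqueness in law hold.
\item[(ii)] Let $d\ge2$ and $0<\beta<1/(1+\alpha)$. There is $F\in L^\infty_TC^\beta_b$ such that, from every initial point, uniqueness in law fails and no weak solution has an absolutely continuous law at time $T/2$.
\end{itemize}
\end{theorem}

\begin{remark}
Theorem \ref{th:comp}-(i) is a simple consequence of the classical comparison principle. We include it to show that the restriction $d\ge2$ is necessary. In particular, the scalar Peano example is exceptional.
\end{remark}

\emph{The exponent $1/3$.} The proof of Theorem \ref{th:main}-(i) starts from an increment identity of the kind used in \cite{CET,DR}. The energy flux through scale $\ell$ is at most $\ell^{-2/3}$ times the squared $L^2$ increment of $f$. We apply the identity to increments in both $x$ and $v$. In this way it also yields the gain of one third of a derivative in $x$, known for $F=0$ from \cite{Bou}. No smallness of $F$ is needed.

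\emph{Below $1/3$.} Here is a heuristic description. A field of wavelength $\ell$ and size $\ell^\beta$, crossed at unit speed, moves a particle by about $\ell^\beta(\ell\tau)^{1/2}$ in time $\tau$. The noise moves it by $\ell$ in time $\tau=\ell^{2/3}$. This suggests the threshold $1/6$ for generic data.

To beat this averaging we use alternating shears, as in \cite{DEIJ,CCS,EL,HR}, but each shear is a short travelling wave. Its amplitude is a sinc pulse, a device familiar from magnetic resonance, so it acts only on velocities in a prescribed interval. The pulses scan the plane of velocities like a space-filling curve. At resolution $\delta$ they can spend a time $\delta^2$ on each cell, and this is just the time that a Brownian velocity stays in the cell. Meanwhile the noise moves $X$ by $\delta^3$. A wave of length $\delta^3$ needs size $\delta$ to compete, whence $1/3$.

With positive probability, the path of $V$ meets a nested sequence of resonant pulses, accumulating at a random time. After that time an infinitesimal displacement is amplified faster than the noise can blur it. Its effect can therefore be chosen without knowing the future of the noise. This is why the \emph{law} is not unique. For (b) and (c) we weight the law by a martingale orthogonal to $W$, an idea that comes from \cite{JY}. Links between anomalous dissipation and non-uniqueness for transport equations appear in \cite{DE,DEIJ,Row}.

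\emph{Open problems.} For $\alpha<2$ and divergence-free drifts, our results leave the range $1/3\le\beta\le1/(1+\alpha)$ open. We do not know whether Theorem \ref{th:aut} holds for $d=2$. Pathwise uniqueness for $d\ge2$ and $\beta>1/(1+\alpha)$ is not addressed here.

Section \ref{s:prel} collects standard tools. Theorem \ref{th:main}-(i) is proved in Section \ref{s:pos}. Section \ref{s:neg} contains the construction for Theorems \ref{th:main}-(ii) and \ref{th:aut}. In both sections the main technical estimate is proved last. Section \ref{s:comp} deals with compressible drifts.

\section{Preliminaries}\label{s:prel}

\subsection{Stable noise and approximate solutions}

We use the standard maximal inequality
\begin{equation}\label{max}
\Pb\Big(\sup_{t\le\tau}|L_t|>r\Big)\le C\tau r^{-\alpha}.
\end{equation}
For $t>0$, the vector $(L_t,\int_0^tL_s\,ds)$ is symmetric $\alpha$-stable and has an integrable characteristic function. Its density $p$ is therefore continuous, with $p(0)>0$. If $p>0$ on the ball $B_r$, then $p*p>0$ on $B_{2r}$, and stability gives $p>0$ on $B_{2^{1-1/\alpha}r}$. Hence $p>0$ everywhere.

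\begin{lemma}\label{l:lim}
Fix $(v,x)$ and let $V=v+L$. Let $X^N$ be processes adapted to $L$ such that
\[
X^N_t=x+\int_0^t\big(V_s+F(s,X^N_s)\big)\,ds+\epsilon^N_t,\qquad \sup_t|\epsilon^N_t|\to0\ \text{ in probability}.
\]
Then there are a subsequence and a weak solution $(V,X)$ of \eqref{sde} such that
\[
\E\big[1_\G\,\varphi(X^N_\theta)\big]\to\E\big[1_\G\,\varphi(X_\theta)\big]
\]
for every bounded Lipschitz $\varphi$, and all events $\G$ and times $\theta$ that are Borel functionals of $V$.
\end{lemma}
\begin{proof}
The derivative of $X^N-\epsilon^N$ is bounded by $|V|+\|F\|_\infty$. So the pairs $(V,X^N-\epsilon^N)$ are tight, for the Skorokhod topology in the first component and the uniform topology in the second. The equation passes to any limit, because $F$ is uniformly continuous in $x$. So does the independence of the future increments of $V$ from the past of the pair. The last assertion follows from Lusin's theorem, since the law of $V$ does not depend on $N$.
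\end{proof}

\subsection{The regularized Kolmogorov equation}\label{s:reg}

Assume [{\bf Div}] and let $\kappa>0$. We recall some facts from linear parabolic theory. Given $g_0\in L^2$ and $j\in L^2([0,T];L^2)^d$, the problem
\begin{equation}\label{src}
\Lc g-\tfrac\kappa2\Delta_xg=-\sqrt\kappa\,\dv_xj,\qquad g(0)=g_0,
\end{equation}
has exactly one distributional solution in $L^\infty([0,T];L^2)$. It belongs to $C([0,T];L^2)\cap L^2([0,T];H^1)$, as one sees by moving $\dv_x(Fg)$ to the right-hand side and taking Fourier transforms. It satisfies
\begin{equation}\label{ken}
\|g(t)\|^2+\int_0^t\big(\|\nabla_vg\|^2+\kappa\|\nabla_xg\|^2\big)ds=\|g_0\|^2+2\sqrt\kappa\int_0^t\langle j,\nabla_xg\rangle\,ds ,
\end{equation}
and it may be tested against solutions of the adjoint equation.

Suppose that $g_0$ is fixed and $j=j^\kappa$ stays bounded as $\kappa\to0$. By \eqref{ken} and the equation, a subsequence converges, weakly in $L^2$ at every time, to an energy solution with initial value $g_0$. The gradients $\nabla_vg$ converge weakly as well.

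Finally, let $f_0$ be a bounded probability density. Then $0\le f^\kappa\le\|f_0\|_\infty$, and $f^\kappa(t)$ is the density of $Z_t=(X_t,V_t)$, where $Z_0$ has density $f_0$ and
\begin{equation}\label{ksde}
dV_t=dW_t,\qquad dX_t=\big(V_t+F(t,X_t)\big)\,dt+\sqrt\kappa\,dB_t .
\end{equation}
Here $(W,B)$ is a $2d$-dimensional $(\F_t)$-Brownian motion. This system is weakly well-posed by Girsanov's theorem.

\section{Incompressible setting: the exponent $1/3$}\label{s:pos}

In this section $F\in L^\infty_TC^{1/3}_b$ satisfies [{\bf Div}], and $[F]$ is its H\"older seminorm.

\subsection{Preliminary estimates}

For $h,w\in\R^d$ write $f^{h,w}(t,x,v)=f(t,x+h,v+w)$ and $\delta_hF=F(t,x+h)-F(t,x)$. Put
\[
S(h,w)=\int_0^T\|f^{h,w}-f\|^2dt,\qquad \omega(\ell)=\sup_{|h|\le\ell}S(h,0).
\]
Fix a smooth even probability density $\rho$, supported in $B_1$ and positive on $\overline{B_{1/2}}$. Let $\rho_r=r^{-d}\rho(\cdot/r)$.

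\begin{lemma}\label{l:khm}
Let $f\in\mathcal E$ with $\Lc f=g\in L^2([0,T];L^2)$. For $\psi\in C_c^\infty(\R^d)$, $w\in\R^d$ and $t\in[0,T]$,
\begin{equation}\label{khm}
\frac12\int_0^t\!\!\iiint\nabla\psi(h)\cdot(w+\delta_hF)\,|f^{h,w}-f|^2\,dx\,dv\,dh\,ds=-\int\psi(h)\,\mathcal R_t(h,w)\,dh,
\end{equation}
where
\[
\mathcal R_t(h,w)=\Big[\langle f,f^{h,w}\rangle\Big]_0^t+\int_0^t\Big(\langle\nabla_vf,\nabla_vf^{h,w}\rangle-\langle g,f^{h,w}\rangle-\langle f,g^{h,w}\rangle\Big)ds .
\]
The function $\mathcal R_t$ is continuous in $(h,w)$.
\end{lemma}
\begin{proof}
The function $f^{h,w}$ solves the same equation as $f$, with source $g^{h,w}$ and with $w+\delta_hF$ added to the transport field. Also $\nabla_xf^{h,w}=\nabla_hf^{h,w}$. Differentiate $\int\psi(h)\langle f,f^{h,w}\rangle\,dh$ in time. The terms containing $v+F(t,x)$ cancel. Integrating the remaining transport term by parts in $h$, we get
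\[
\int\psi\,\mathcal R_t\,dh=\int_0^t\!\!\iiint\nabla\psi(h)\cdot(w+\delta_hF)\,f\,f^{h,w}\,dx\,dv\,dh\,ds .
\]
To justify the differentiation, multiply by a cut-off $\chi(v/R)$ and expand in Fourier series in $x$. Each mode lies in $L^2_tH^1_v$ and has its time derivative in $L^2_tH^{-1}_v$, so the product rule applies. The rapid decay of $\hat\psi$ allows us to sum the modes. The cut-off commutes with the transport terms and produces errors $O(1/R)$.

The last integral vanishes if $ff^{h,w}$ is replaced by $f^2$, since $\dv_h\delta_hF=0$. After the substitution $x\to x-h$, the same is true for $(f^{h,w})^2$. This gives \eqref{khm}. The continuity of $\mathcal R_t$ is the continuity of translations in $L^2$.
\end{proof}

The proof of the next estimate is deferred to Section \ref{s:hyp}.

\begin{proposition}\label{p:hyp}
If $f\in\mathcal E$ and $\Lc f\in L^2([0,T];L^2)$, then $\omega(\ell)=o(\ell^{2/3})$ as $\ell\to0$.
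\end{proposition}

\subsection{Proof of Theorem \ref{th:main}-(i)}

Let $f$ be an energy solution. Apply \eqref{khm} with $g=0$, $w=0$ and $\psi=\rho_\ell$. The left-hand side is at most $C[F]\ell^{-2/3}\omega(\ell)$ in absolute value, and this tends to $0$. Hence $\mathcal R_t(0,0)=0$, which is \eqref{energy}. Uniqueness follows by linearity, and existence follows from Section \ref{s:reg}.

By uniqueness, $f^\kappa$ converges weakly to $f$. Then \eqref{ken} and weak lower semicontinuity give
\[
\limsup_{\kappa\to0}\kappa\int_0^T\|\nabla_xf^\kappa\|^2dt\le\|f_0\|^2-\|f(T)\|^2-\int_0^T\|\nabla_vf\|^2dt=0. \tag*{\qed}
\]

\subsection{Proof of Proposition \ref{p:hyp}}\label{s:hyp}

Put $D=\int_0^T\|\nabla_vf\|^2dt$. We first show that
\begin{equation}\label{limsup}
\limsup_{\ell\to0}\ell^{-2/3}\omega(\ell)\le C(d,[F])\,D .
\end{equation}
By Plancherel's theorem,
\begin{equation}\label{Sw}
S(h,w)\le2S(h,0)+2|w|^2D,\qquad\Big|\frac{S(h,w)+S(h,-w)}2-S(h,0)\Big|\le|w|^2D .
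\end{equation}
For the second inequality, note that the Fourier multiplier is $2\cos(\xi\cdot h)(1-\cos(\eta\cdot w))$.

Let $\bar S(r)=\int\rho_r(h)S(h,0)\,dh$ and $\psi_r^i(h)=h_i\rho_r(h)/r$. Then
\[
\bar S(0+)=0,\qquad \bar S'(r)=-\sum_i\int\partial_i\psi^i_r(h)\,S(h,0)\,dh .
\]
We have $\int\psi_r^i=0$, $\|\psi^i_r\|_{L^1}\le1$ and $\|\nabla\psi_r^i\|_{L^1}\le C/r$.

Fix $\Lambda\ge1$. For $r\le\ell$ put $s=\Lambda(\ell r)^{1/6}$, and apply \eqref{khm} with $t=T$, $\psi=\psi^i_r$, and $w$ equal to $\pm s$ times the $i$-th basis vector. Since $\int\psi_r^i=0$, the right-hand side is bounded by the oscillation $\eta(\ell)$ of $\mathcal R_T$ on $\{|h|\le\ell,\ |w|\le\Lambda\ell^{1/3}\}$. This oscillation tends to $0$ with $\ell$. Using the first inequality in \eqref{Sw}, we obtain
\[
s\,\Big|\int\partial_i\psi^i_r(h)\,S(h,w)\,dh\Big|\le C[F]\,r^{-2/3}\big(\omega(\ell)+s^2D\big)+2\eta(\ell).
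\]
Averaging over the two signs and using the second inequality in \eqref{Sw} gives
\[
|\bar S'(r)|\le C\Big(\frac{s^2D}{r}+\frac{[F]\,(\omega(\ell)+s^2D)}{s\,r^{2/3}}+\frac{\eta(\ell)}s\Big),
\]
with $C=C(d)$. With our choice of $s$, every term is integrable at $r=0$, and
\[
\bar S(\ell)\le\frac{C[F]}\Lambda\,\omega(\ell)+C\Big((\Lambda^2+\Lambda[F])D+\eta(\ell)\Big)\ell^{2/3}.
\]

The function $\sqrt{S(\cdot,0)}$ is subadditive. For $|h|\le\ell/4$, average the inequality $S(h,0)\le2S(h',0)+2S(h-h',0)$ over $|h'|\le\ell/4$. This shows that $\omega(\ell)\le16\,\omega(\ell/4)\le C\bar S(\ell)$. For $\Lambda$ large in terms of $d$ and $[F]$, the first term above can therefore be absorbed, and \eqref{limsup} follows.

Now apply \eqref{limsup} to $f-\tilde f$, where $\tilde f$ is smooth and compactly supported. This is allowed because $\Lc\tilde f$ is square integrable. The function $\omega$ of $\tilde f$ is $O(\ell^2)$, and $\int_0^T\|\nabla_v(f-\tilde f)\|^2dt$ can be made arbitrarily small. \qed

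\section{Incompressible setting: below the exponent $1/3$}\label{s:neg}

Put $\eps=1/100$. The integer $n_0$ is large, depending only on $d$ and $T$. All inequalities between scales are asserted for levels $n\ge n_0$.

\subsection{Construction of the drift}

Let $e_n=(1,0)$ for odd $n$ and $e_n=(0,1)$ for even $n$. Define
\begin{gather*}
\delta_n=2^{-n^4},\qquad R_n=2^{\lfloor n^{7/2}\rfloor},\qquad A_n=4^n,\qquad K_n=\delta_{n-2}/\delta_n,\\
\tau_n=\delta_n\delta_{n-1}R_n^{-8},\qquad\sigma_n=\tau_n/R_n,\qquad k_n=2R_n^{10}\delta_n^{-2}\delta_{n-1}^{-1}.
\end{gather*}
From one level to the next, each of $\delta_n,R_n,\tau_n,\sigma_n,k_n$ changes by a factor $2^{O(n^3)}$. We will often use that $2^{O(n^3)}=R_n^{o(1)}$ and $R_n=\delta_n^{-o(1)}$. The numbers $k_n$ and $K_n$ are integers, and
\begin{equation}\label{scales}
k_n\sigma_n\delta_n=2R_n,\qquad k_n\tau_n\delta_n=2R_n^2,\qquad K_{n+1}\tau_{n+1}\le\tau_n/4,\qquad k_{n+1}\ge2^{n^3}k_n .
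\end{equation}

\paragraph{The tree.} A \emph{node} of level $n$ is a time interval $I=[a,a+\tau_n]$ together with a half-open rectangle $Q\subset\R^2$ of velocities. The rectangle has side $\delta_n$ in direction $e_n$ and side $\delta_{n-1}$ in direction $e_{n-1}$. We write $u_I$ for its centre and put $t_I=a+\frac34\tau_n$.

The root has level $n_0$, with $a=T/2$ and $u_I=0$. We assume $\tau_{n_0}<T/2$ and write $t_*$ for the time $t_I$ of the root.

A node of level $n$ has $K_{n+1}$ children. Their rectangles are obtained by dividing the side of $Q$ in direction $e_{n+1}=e_{n-1}$ into equal parts. Their time intervals are consecutive and start at $a$. By \eqref{scales}, they lie in the first quarter of $I$. The rectangles of the descendants of $I$ of any given level tile $Q$.

\paragraph{The pulses.} Fix an even function $\varpi\in C_c^\infty(-1,1)$ with $\varpi(0)=1$, and let $p_n(r)=\varpi(r)\sin(R_nr)/(\pi r)$. Then
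\[
\|p_n\|_\infty\le CR_n,\qquad\|p_n'\|_\infty\le CR_n^2,\qquad\|p_n\|_{L^1}\le Cn^4 .
\]
Its Fourier transform is $\hat p_n(\xi)=\int p_n(r)\cos(\xi r)\,dr=\frac1{2\pi}\int_{\xi-R_n}^{\xi+R_n}\hat\varpi$. Since $\hat\varpi$ decays rapidly and has integral $2\pi$,
\begin{equation}\label{filter}
\big|\hat p_n(\xi)-1_{\{|\xi|<R_n\}}\big|\le C/R_n\qquad\text{if }\big||\xi|-R_n\big|\ge R_n^{1/2}.
\end{equation}
To each node $I$ of level $n>n_0$ we attach the shear
\[
b_I(s,y)=\frac{A_n}{k_{n-1}\sigma_n}\,p_n\Big(\frac{s-t_I}{\sigma_n}\Big)\cos\Big(k_n\big(y-(s-t_I)u_I\big)\cdot e_n\Big)\,e_{n-1},\qquad(s,y)\in\R\times\R^2 .
\]
It is periodic and divergence-free in $y$. Its time support lies in the second half of $I$, so no two pulses overlap in time. Let $b=\sum_Ib_I$, and let $b^N$ be the sum over the levels $n\le N$.

By \eqref{scales}, the sum of the pulses of level $n$ is bounded by $CA_n\delta_nk_n/k_{n-1}=\delta_n^{1+o(1)}$. Its Lipschitz constant in $(s,y)$ is at most $\delta_n^{1+o(1)}(k_n+R_n/\sigma_n)=\delta_n^{-2+o(1)}$. Its $C^\beta$ norm is thus at most $\delta_n^{1-3\beta+o(1)}$. Hence $b\in C^\beta_b(\R^3)$ for every $\beta<1/3$, and $b^N\to b$ uniformly.

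The drift of Theorem \ref{th:main}-(ii) is
\begin{equation}\label{F1}
F(t,x)=\big(b(t,x_1,x_2)-b(t_*-t,x_1,x_2),\,0,\dots,0\big).
\end{equation}
The first term vanishes for $t\le T/2$, and the second for $t\ge T/2$. The second term is only needed for (c). The drift of Theorem \ref{th:aut} is
\begin{equation}\label{F2}
F(x)=\big(b(x_3,x_1,x_2),\,0,\dots,0\big),
\end{equation}
with $b$ extended $2\pi$-periodically in its first variable. Both drifts satisfy [{\bf Div}] and have the stated regularity.

\subsection{Preliminary estimates}

Fix any node $I_m$, of level $m\ge n_0$. Let $P:I_m\to\R^2$ and $c:I_m\to[1/2,2]$ be c\`adl\`ag paths. They select a decreasing sequence of nodes as follows. Suppose that $I_n=[a_n,a_n+\tau_n]$, with rectangle $Q_n$, has been selected and that $P_{a_n}\in Q_n$. Then $I_{n+1}$ is the child whose rectangle contains $P_{a_n}$. We write $t_n=t_{I_n}$ for these nodes, and $\lambda Q$ for the dilation of $Q$ about its centre.

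We call $(P,c)$ \emph{admissible} if $P_{a_m}\in\frac12Q_m$ and, for every $n\ge m$:
\begin{itemize}
\item[(S1)] $|P_s-P_{a_n}|+|c_s-c_{a_n}|\le\delta_nR_n^{-3}$ for all $s\in I_n$;
\item[(S2)] $P_{a_n}$ is at distance at least $\delta_{n+1}R_{n+1}^{-1/2}$ from the two sides of $Q_{n+1}$ orthogonal to $e_{n+1}$.
\end{itemize}
Since $\delta_nR_n^{-3}<\delta_{n+1}R_{n+1}^{-1/2}$, these conditions up to level $n$ imply by induction that $P_s\in Q_{n+1}$ for all $s\in I_n$. So the selection cannot stop before one of the conditions fails.

Let $N>m$, and put
\[
s_0=a_N+\tau_N/4 .
\]
For $\gamma=(\gamma_m,\dots,\gamma_N)$, define $\Theta(\gamma)=\vartheta_m$ by the recursion
\begin{equation}\label{rec}
\vartheta_N=\gamma_N,\qquad\vartheta_n=\gamma_n+c_{s_0}A_{n+1}\cos\vartheta_{n+1}\quad(m\le n<N).
\end{equation}
The Lipschitz constant of $\Theta$ in $\gamma_n$ is at most $\prod_{j=1}^n2A_j\le2^{(n+1)^2}$. Therefore
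\begin{equation}\label{stab}
|\Theta(\gamma)-\Theta(\gamma')|\le\eps\qquad\text{if }|\gamma_n-\gamma'_n|\le2\cdot2^{-n^{5/2}}\text{ for all }n .
\end{equation}

The next proposition is the core of the argument. It predicts the position at time $t_m$ from the position and velocity at time $s_0$. Its proof is deferred to Section \ref{s:core}.

\begin{proposition}\label{p:core}
Let $(P,c)$ be admissible, and let $\tilde b$ be $b$ or $b^N$. Let $\zeta$ be a continuous path with $\zeta_{s_0}=0$ such that
\begin{equation}\label{Z}
k_n|\zeta_s-\zeta_{t_I}|\le R_n^{-1/4}\qquad\text{for }|s-t_I|\le\sigma_n,
\end{equation}
for every node $I$ of level $n\in(m,N]$ with $s_0<t_I<t_m$. Let $Y$ be any solution of
\[
Y_s=y+\int_{s_0}^s\big(P_r+c_r\tilde b(r,Y_r)\big)\,dr+\zeta_s,\qquad s\in[s_0,t_m].
\]
Define
\begin{equation}\label{gamma}
\gamma_n=k_n\big(y+(t_n-s_0)P_{s_0}+\zeta_{t_n}\big)\cdot e_n,\qquad m\le n\le N .
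\end{equation}
Then $k_mY_{t_m}\cdot e_m=\Theta(\gamma+\epsilon)$, where $|\epsilon_n|\le2^{-n^{5/2}}$ for all $n$.
\end{proposition}

We treat the drifts \eqref{F1} and \eqref{F2} together by means of a \emph{clock}. Put $\Sigma_t=t$ in case \eqref{F1} and $\Sigma_t=X^3_t$ in case \eqref{F2}. In both cases $\Sigma$ is determined by $V$ and the initial point, and $\dot\Sigma$ equals $1$ or $V^3$. Fix a time $t^\circ>0$, equal to $a_m$ in case \eqref{F1}. Write $U=(V^1,V^2)$ and set
\[
\theta(s)=\inf\{t\ge t^\circ:\Sigma_t\ge s\},\qquad c_s=1/\dot\Sigma_{\theta(s)},\qquad P_s=c_sU_{\theta(s)} .
\]
Let $\G$ be the event that
\begin{itemize}
\item $\Sigma_{t^\circ}\in[a_m-\tau_m,a_m]$,
\item $\dot\Sigma\in[1/2,2]$ on $[t^\circ,t^\circ+4\tau_m]$, and
\item $(P,c)$ is admissible.
\end{itemize}
On $\G$, for any solution of \eqref{sde}, the path $Y_s=(X^1,X^2)_{\theta(s)}$ solves $\dot Y=P+c\,b(s,Y)$ on $I_m$.

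\begin{lemma}\label{l:adm}
Suppose that $U_{t^\circ}$ is uniformly distributed on $\frac14Q_m$. In case \eqref{F2}, suppose also that $(V^3,X^3)_{t^\circ}$ is independent of $U_{t^\circ}$ and uniformly distributed on $[1,1+\delta_m^2]\times[a_m-\tau_m,a_m]$. Then $\Pb(\G)\ge1-C(d,\alpha)R_m^{-1/2}$.
\end{lemma}
\begin{proof}
Let $E$ be the event that $|L_t-L_{t^\circ}|\le\delta_mR_m^{-3}/20$ on $[t^\circ,t^\circ+4\tau_m]$. On $E$, the speed $\dot\Sigma$ is close to $1$, so the clock crosses $I_m$ during this time. Moreover $P_{a_m}\in\frac12Q_m$, and $|P_s-P_r|+|c_s-c_r|\le4|V_{\theta(s)}-V_{\theta(r)}|$ for $r,s\in I_m$.

Each $\theta(a_n)$ is a stopping time, taken to be infinite if the selection stops earlier. On $E$, the clock crosses $I_n$ in time at most $2\tau_n$. By the strong Markov property and \eqref{max}, the probability that $E$ holds and (S1) fails at level $n$ is at most
\[
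C\tau_n\delta_n^{-2}R_n^6=CR_n^{-2}\delta_{n-1}/\delta_n\le CR_n^{-1}.
\]
In the same way, $\Pb(E^c)\le CR_m^{-1}$.

The variable $U_{t^\circ}$ is independent of the clock and of the later increments of $L$. Hence, for each fixed $a\in I_m$, the law of $P_a$ restricted to $E$ has a density bounded by $C/|Q_m|$. Suppose that (S2) fails at level $n$. Then some descendant $[a,a+\tau_n]$ of $I_m$, with rectangle $Q$, has $P_a$ in a fixed subset of $Q$ of area at most $2R_{n+1}^{-1/2}|Q|$. These rectangles tile $Q_m$, so the probability of this failure, on $E$, is at most $CR_{n+1}^{-1/2}$. Summing over $n\ge m$ completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}-(ii)-(a) and of Theorem \ref{th:aut}}

Fix $\alpha$ and an initial point. Choose a node $I_m$ of so high a level that the bound in Lemma \ref{l:adm} is positive. In case \eqref{F2} we may take $t^\circ+4\tau_m$ as small as we wish. The law of $U_{t^\circ}$ in case \eqref{F1}, and that of $(U,V^3,X^3)_{t^\circ}$ in case \eqref{F2}, has a positive density. By the Markov property and Lemma \ref{l:adm}, $\Pb(\G)>0$.

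For $N>m$ we define two approximate solutions $X^{N,\pm}$. Replace $b$ by $b^N$ in the drift. The drift is then Lipschitz, so the equation has a unique solution, which is adapted to $L$. The node $I_N$ is selected before the clock reaches $s_0$, so $\theta(s_0)$ is a stopping time. We modify the solution at this time, provided that it is finite and $c_{s_0}\in[1/2,2]$.

Let $y$ be the current value of $(X^1,X^2)$, and define $\gamma$ by \eqref{gamma} with $\zeta=0$. Each map $\vartheta\mapsto\gamma_n+c_{s_0}A_{n+1}\cos\vartheta$ sends $\T$ onto $\T$. So there is a smallest $\eta^\pm\in[0,2\pi]$ such that
\[
\cos\Theta(\gamma_m,\dots,\gamma_{N-1},\gamma_N+\eta^\pm)=\pm1 .
\]
It depends only on the past. We let $(X^1,X^2)$ jump to $y+\eta^\pm e_N/k_N$, and then continue to solve the equation.

The jump adds $\eta^\pm$ to $\gamma_N$. For $n<N$ it changes $\gamma_n$ by at most $2\pi k_n/k_N\le2^{-n^{5/2}}$. Put $\varphi(x)=\cos(k_m(x_1,x_2)\cdot e_m)$. Proposition \ref{p:core} and \eqref{stab} give
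\[
\pm\varphi\big(X^{N,\pm}_{\theta(t_m)}\big)\ge\tfrac12\qquad\text{on }\G .
\]
The size of the jump and $\|b-b^N\|_\infty$ both tend to $0$. By Lemma \ref{l:lim}, there are weak solutions $X^\pm$ with
\[
\pm\E\big[1_\G\,\varphi(X^\pm_{\theta(t_m)})\big]\ge\tfrac12\Pb(\G)>0 .
\]
The two pairs $(V,X^\pm)$ therefore have different laws. \qed

\subsection{Proof of Theorem \ref{th:main}-(ii)-(b),(c)}

Now $\alpha=2$, $F$ is given by \eqref{F1}, and $I_m$ is the root. Thus $m=n_0$, $t^\circ=T/2$, $t_m=t_*$, $c=1$ and $P=U$. Let $f_0$ be a bounded probability density, and let $Z=(X,V)$ solve \eqref{ksde} with this initial density.

Let $\nu$ be the uniform density on $\frac14Q_m\times[0,1]^{d-2}$. The density $q$ of $V_{T/2}$ is continuous, positive and independent of $\kappa$. So there is $c_0>0$ such that
\[
\Xi:=c_0\,\nu(V_{T/2})/q(V_{T/2})\le1 .
\]
Under $\Qb=c_0^{-1}\Xi\,\Pb$, the variable $V_{T/2}$ has density $\nu$, and $(W,B)$ is still a Brownian motion after time $T/2$. By Lemma \ref{l:adm}, $\Qb(\G)\ge1-\eps$. Put
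\[
\phi(x,v)=\cos\big(k_m(x_1,x_2)\cdot e_m\big)\chi(v),
\]
where $\chi\in C_c^\infty(\R^d;[0,1])$ is chosen so that $\Qb(\chi(V_{t_*})=1)\ge1-\eps$.

\paragraph{First step: choice of the level.} Let $\kappa_n=k_n^{-2}\tau_n^{-1}$. The sequence $\kappa_nR_n^{1/5}$ decreases to $0$, and consecutive terms differ by a factor $2^{O(n^3)}$. For small $\kappa$, let $N$ be the largest level with $\kappa\le\kappa_NR_N^{1/5}$. Then $N\to\infty$ as $\kappa\to0$, and $\kappa\ge\kappa_NR_N^{1/10}$. Consequently
\[
\Delta:=N^2/(\kappa k_N^2)\le\tau_N/4 .
\]

Let $\mathcal A$ be the event that the selection reaches level $N$, and put $s_0=T$ outside $\mathcal A$. Then $s_0$ is a stopping time with finitely many values, and $\G\subset\mathcal A\in\F_{s_0}$. Let $\zeta_s$ consist of the first two coordinates of $\sqrt\kappa(B_s-B_{s_0})$.

For $n\le N$ we have $k_n^2\kappa\sigma_n\le R_n^{-4/5}$, and there are at most $\delta_n^{-2}$ nodes of level $n$. By the Gaussian maximal inequality, \eqref{Z} fails with $\Qb$-probability at most
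\[
\sum_{n>n_0}C\delta_n^{-2}\exp\big(-R_n^{3/10}/C\big)\le\eps .
\]
The vector $k_N\zeta_{s_0+\Delta}$ is Gaussian with covariance $N^2I$. For small $\kappa$, its norm exceeds $N^2$ with probability at most $\eps$.

\paragraph{Second step: a martingale orthogonal to $W$.} On $\mathcal A$, define $\gamma$ by \eqref{gamma} with $y=(X^1,X^2)_{s_0}$. Put
\[
\gamma'_N=\gamma_N,\qquad\gamma'_n=\gamma_n-k_n\zeta_{s_0+\Delta}\cdot e_n\quad(n<N),\qquad G=1_{\mathcal A}\cos\Theta(\gamma').
\]
Since $N^2k_n/k_N\le2^{-n^{5/2}}$ for $n<N$, Proposition \ref{p:core} and \eqref{stab} yield
\begin{equation}\label{pred}
\Qb\big(|\phi(Z_{t_*})-G|>\eps\big)\le4\eps .
\end{equation}

Condition on $\F_{s_0}$ and on the increments of $B$ after time $s_0+\Delta$. This fixes $\gamma'_n$ for $n<N$, while $\gamma'_N$ is Gaussian with variance $N^2$. We claim that $\Theta(\gamma')$ is then almost uniform modulo $2\pi$.

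The $2\pi$-periodization of an integrable function on $\R$ differs from its mean by at most the variation of the function. Hence $\gamma'_N$ modulo $2\pi$ is within $C/N$ of the uniform law, in total variation. Next, if $\vartheta$ is uniform on $\T$, then $A\cos\vartheta$ has density $\pi^{-1}(A^2-z^2)^{-1/2}$. Its restriction to $|z|\le A-1$ has variation $O(A^{-1/2})$ and mass $1-O(A^{-1/2})$. So every translate of $A\cos\vartheta$, modulo $2\pi$, is within $CA^{-1/2}$ of uniform. Total variation distance does not increase under maps. Following \eqref{rec}, we find that $\Theta(\gamma')$ modulo $2\pi$ is within
\[
C/N+C\sum_{n>n_0}A_n^{-1/2}\le\eps
\]
of uniform. In particular, $\operatorname{Var}(G\,|\,\F_{s_0})\ge\frac12-2\eps$ on $\mathcal A$.

Let $M=G-\E[G\,|\,\F_{s_0}]$, so that $|M|\le2$. Conditional expectations given $\F_{s_0}$ are the same under $\Pb$ and $\Qb$. By \eqref{pred},
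\begin{equation}\label{corr}
\E\big[\Xi M\phi(Z_{t_*})\big]=c_0\,\E_\Qb\big[M\phi(Z_{t_*})\big]\ge c_0\Big(\big(\tfrac12-2\eps\big)(1-\eps)-18\eps\Big)\ge\frac{c_0}4 .
\end{equation}
The variable $G$ depends only on $\F_{s_0}$ and on the increments of $B$ over $[s_0,t_*]$. It does not involve the future of $W$. By martingale representation,
\[
M_t:=\E[M\,|\,\F_t]=\int_0^tH_s\cdot dB_s,\qquad\E\int_0^T|H_s|^2ds\le1,
\]
where $H$ vanishes outside $[s_0,t_*]$.

\paragraph{Third step: conclusion.} Define
\[
g^\kappa(t,z)=f^\kappa(t,z)\,\E[\Xi M_t\,|\,Z_t=z],\qquad j^\kappa(t,z)=f^\kappa(t,z)\,\E[\Xi H_t\,|\,Z_t=z].
\]
Then $|g^\kappa|\le2f^\kappa$ and $\int g^\kappa(t)=0$. Also $g^\kappa(t)=0$ for $t\le T/2$. By Jensen's inequality, $\int_0^T\|j^\kappa\|^2dt\le\|f_0\|_\infty$.

Apply It\^o's formula to $\Xi M_t\varphi(Z_t)$, for a test function $\varphi$. The covariation term is $\sqrt\kappa\,\Xi H_t\cdot\nabla_x\varphi(Z_t)\,dt$. This shows that $g^\kappa$ solves \eqref{src}, with $g_0=0$ and $j=j^\kappa$. By \eqref{corr}, $\langle g^\kappa(t_*),\phi\rangle\ge c_0/4$.

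By Section \ref{s:reg}, along a subsequence $f^\kappa$ and $g^\kappa$ converge to energy solutions $f$ and $g$, with initial values $f_0$ and $0$. We have
\[
|g|\le2f\le2\|f_0\|_\infty,\qquad\langle g(t_*),\phi\rangle\ge c_0/4 .
\]
The law of $V_t$ does not depend on $\kappa$, so no mass escapes to infinity. Thus $\int f(t)=1$ and $\int g(t)=0$. The functions $f\pm g/2$ are the two solutions required in (b).

For (c), fix one density $f_0$ in the construction above. Let $u^\kappa$ solve the adjoint equation
\[
\partial_tu+(v+F)\cdot\nabla_xu+\tfrac12\Delta_vu+\tfrac\kappa2\Delta_xu=0\quad\text{on }[T/2,t_*],\qquad u(t_*)=\phi .
\]
Testing the equation for $g^\kappa$ against $u^\kappa$ gives, for all small $\kappa$,
\[
\frac{c_0}4\le\sqrt\kappa\int_{T/2}^{t_*}\langle j^\kappa,\nabla_xu^\kappa\rangle\,dt\le\|f_0\|_\infty^{1/2}\Big(\kappa\int_{T/2}^{t_*}\|\nabla_xu^\kappa\|^2dt\Big)^{1/2}.
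\]
By \eqref{F1}, $F(t,x)=-F(t_*-t,x)$ for $0\le t\le t_*-T/2$. On this interval, $u^\kappa(t_*-t,x,-v)$ is therefore the solution of \eqref{pde} with initial value $\phi(x,-v)$. This proves (c). \qed

\subsection{Proof of Proposition \ref{p:core}}\label{s:core}

Put $\vartheta_n=k_nY_{t_n}\cdot e_n$. It suffices to show that these numbers satisfy \eqref{rec} with $\gamma_n$ replaced by $\gamma_n+\epsilon_n$.

Fix $n\in[m,N]$ and note that $[s_0,t_n]\subset I_n$. By (S1) and \eqref{scales}, replacing $P_r$ by $P_{s_0}$ on this interval changes $\vartheta_n$ by at most $2k_n\tau_n\delta_nR_n^{-3}=4/R_n$. Thus
\begin{equation}\label{start}
\vartheta_n=\gamma_n+k_n\int_{s_0}^{t_n}c_s\,\tilde b(s,Y_s)\cdot e_n\,ds+O(1/R_n).
\end{equation}
The only pulses active during $I_n$ belong to $I_n$ and to its descendants. Those of levels $n$ and $n+2$ are orthogonal to $e_n$. If $n=N$, all descendants end by time $s_0$, so the integral vanishes and we are done. Let $n<N$.

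\paragraph{Descendants of level $l\ge n+3$.} There are $\delta_{n-1}\delta_n/(\delta_{l-1}\delta_l)$ of them. Each contributes at most $2A_l\|p_l\|_{L^1}k_n/k_{l-1}$ to \eqref{start}. Inserting the definition of $k_n$, their total contribution is at most
\[
Cl^44^l\Big(\frac{R_n}{R_{l-1}}\Big)^{10}\frac{\delta_{l-1}\delta_{l-2}}{\delta_n\delta_l}\le Cl^44^l\Big(\frac{R_{l-3}}{R_{l-1}}\Big)^{10}\frac{\delta_{l-1}\delta_{l-2}}{\delta_{l-3}\delta_l}.
\]
The last fraction is $2^{O(l^2)}$, because $l^4+(l-3)^4-(l-1)^4-(l-2)^4=O(l^2)$. Also $R_{l-3}/R_{l-1}\le2^{-l^{5/2}}$. So level $l$ contributes at most $2^{-9l^{5/2}}$, and all these levels together contribute at most $2^{-8n^{5/2}}$.

\paragraph{Children.} Put $j=n+1$. The children that precede $I_j$ end before $s_0$. The pulses of $I_j$ and of the later children lie entirely in $[s_0,t_n]$. Let $I$ be one of these nodes.

For $|s-t_I|\le\sigma_j$, only $b_I$ is active, and it does not move $Y\cdot e_j$. By (S1) and \eqref{scales}, the error made by freezing $P$ at $P_{a_n}$ in the phase of $b_I$ is at most
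\[
k_j\sigma_j\delta_nR_n^{-3}=2R_jR_n^{-3}\delta_n/\delta_j\le1/R_j .
\]
Together with \eqref{Z}, this gives, for $s=t_I+\sigma_jr$ and $|r|\le1$,
\[
k_j\big(Y_s-(s-t_I)u_I\big)\cdot e_j=k_jY_{t_I}\cdot e_j+\xi_Ir+O(R_j^{-1/4}),\qquad\xi_I:=\frac{2R_j}{\delta_j}\,(P_{a_n}-u_I)\cdot e_j .
\]
By (S1), we also have $c_s=c_{s_0}+O(R_j^{-1/4})$. Since $p_j$ is even,
\[
k_n\int c_s\,b_I(s,Y_s)\cdot e_n\,ds=c_{s_0}A_j\,\hat p_j(\xi_I)\cos\big(k_jY_{t_I}\cdot e_j\big)+O\big(A_jj^4R_j^{-1/4}\big).
\]
By (S2), $|\xi_I|\le R_j-2R_j^{1/2}$ if $I=I_j$, and $|\xi_I|\ge R_j+2R_j^{1/2}$ for every other child. By \eqref{filter}, the children therefore contribute
\[
c_{s_0}A_j\cos\vartheta_j+O\big(K_jA_jj^4R_j^{-1/4}\big)
\]
in total. The error is at most $R_j^{-1/5}$.

The three errors $O(1/R_n)$, $2^{-8n^{5/2}}$ and $R_{n+1}^{-1/5}$ add up to at most $2^{-n^{5/2}}$. \qed

\section{Compressible setting}\label{s:comp}

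\subsection{Proof of Theorem \ref{th:comp}-(i)}

Fix $X_0$ and a path of $L$. Let $X$ and $X'$ solve the equation with initial velocities $v<v'$, and put $z=X'-X$. By uniform continuity of $F$, there is $r>0$ such that $\dot z\ge(v'-v)/2$ almost everywhere on $\{|z|\le r\}$. Hence $z_t>0$ for all $t>0$.

For a fixed rational $t>0$, the intervals between the minimal and the maximal solution at time $t$ are thus disjoint as $v$ varies. Only countably many of them can be non-degenerate. So the equation has exactly one solution for all but countably many $v$. By Fubini's theorem, for almost every $v$ it has exactly one solution for almost every path of $L$. \qed

\subsection{Proof of Theorem \ref{th:comp}-(ii)}

No scanning is needed here. Before time $t_0=T/2$, a sequence of traps records the velocity in the position. After $t_0$, the drift reads this record and cancels the velocity. The drift involves only $Y=(X^1,X^2)$. We keep the notation $U$ and $e_n$, and use the maximum norm on $\R^2$.

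\paragraph{First step: the drift.} Choose $p$ and $q$ with $\alpha<q<p-1$ and $p\beta<1$. For $n\ge n_1$, with $n_1$ large, put
\[
\mu_n=3^{-n^2},\qquad r_n=\mu_n^p,\qquad\lambda_n=\mu_{n+1}/r_{n+1},\qquad h_n=\mu_n^q,\qquad h'_n=r_{n+2}/\mu_n .
\]
Then $h'_n\le h_n$ and $\mu_n/\lambda_n\le2^{-n}r_n$. Also $\lambda_nh_n$ grows like a negative power of $\mu_n$.

A \emph{cell} $J$ of level $n$ consists of a velocity square with centre $v_J$ and side $\mu_n$, and a position square with centre $y_J$ and side $r_n$. The root cell has level $n_1$ and $v_J=y_J=0$. The children $J'$ of $J$ are obtained by dividing its velocity square into squares of side $\mu_{n+1}$ and setting
\[
y_{J'}=y_J+(v_{J'}-v_J)/\lambda_n .
\]
Since $\mu_n/\mu_{n+1}$ is odd, $y_{J'}-y_J\in r_{n+1}\Z^2$. The position squares of the children tile the square with centre $y_J$ and side $\mu_n/\lambda_n$.

Let $D_J=\{y:|y-y_J|\le(\frac12-2^{-n})r_n\}$. Let $\chi_J$ be a cut-off which equals $1$ on $D_J$, is supported in the open position square of $J$, and has Lipschitz constant $C2^n/r_n$. Let $\bar v_n$ be the sum of $(v_{J'}-v_J)\chi_{J'}$ over all pairs of a parent $J$ and a child $J'$ of level at most $n$. Then $\bar v_n=v_J$ on $D_J$ for every cell $J$ of level $n$.

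Fix a Lipschitz $1$-periodic function $\Pi$ with $\Pi=\pm1$ on $\pm[1/8,3/8]$. The first two components of $F$ are
\[
\begin{cases}
\displaystyle-\bar v_n(y)-\lambda_n\sum_J\chi_J(y)\,(y-y_J),&t_0-h_n\le t<t_0-h_{n+1},\\[8pt]
\displaystyle-\bar v_n(y)+\frac{r_n}{4(h'_n-h'_{n+1})}\sum_J\chi_J(y)\,\Pi\Big(\frac{(y-y_J)\cdot e_n}{r_{n+1}}\Big)e_{n-1},&t_0+h'_{n+1}\le t<t_0+h'_n,
\end{cases}
\]
where the sums run over the cells of level $n$. They vanish at all other times, and the other components of $F$ are zero.

Each of these sums, with its prefactor, is bounded by $\mu_n^{1+o(1)}$ and has Lipschitz constant at most $\mu_n^{1-p+o(1)}$. The same holds for $\bar v_n-\bar v_{n-1}$. Their $C^\beta$ norms are at most $\mu_n^{1-p\beta+o(1)}$, which is summable. So $F\in L^\infty_TC^\beta_b$. Away from time $t_0$, the drift is Lipschitz in space.

\paragraph{Second step: recording the velocity.} Let $\mathcal C$ be the set of points $v$ in the root velocity square such that, for every $n>n_1$, some cell $J_n$ of level $n$ satisfies $|v-v_{J_n}|\le(\frac12-2^{1-n})\mu_n$. This set has positive area. Let $J_{n_1}$ be the root. Let $\G$ be the event that
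\[
Y_{t_0-h_{n_1}}\in D_{J_{n_1}},\qquad U_{t_0}\in\mathcal C,\qquad\sup_{|t-t_0|\le h_n}|U_t-U_{t_0}|\le\mu_{n+2}\ \text{ for all }n\ge n_1 .
\]
The drift vanishes before time $t_0-h_{n_1}$, so $\G$ is determined by $V$.

By \eqref{max} and $q>\alpha$, the third condition has positive probability. It involves only increments after time $t_0-h_{n_1}$. At that time $(U,Y)$ has a positive density, whatever the initial point. Integrating over the value of $U$ at that time gives $\Pb(\G)>0$.

We work on $\G$, with $v=U_{t_0}$. Suppose that $Y_{t_0-h_n}\in D_{J_n}$. As long as $Y$ is in $D_{J_n}$ during the $n$-th window, $z=Y-y_{J_n}$ solves
\[
\dot z=U_t-v_{J_n}-\lambda_nz .
\]
Since $|U_t-v_{J_n}|\le\mu_n$ and $\mu_n/\lambda_n\le r_n/4$, the solution stays in $D_{J_n}$. At time $t_0-h_{n+1}$,
\[
\Big|z-\frac{v-v_{J_n}}{\lambda_n}\Big|\le\frac{\mu_{n+2}}{\lambda_n}+r_ne^{-\lambda_nh_n/2}\le2^{-n-1}r_{n+1}.
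\]
The point $y_{J_n}+(v-v_{J_n})/\lambda_n$ equals $y_{J_{n+1}}+(v-v_{J_{n+1}})/\lambda_n$, which is within $(\frac12-2^{-n})r_{n+1}$ of $y_{J_{n+1}}$. Hence $Y_{t_0-h_{n+1}}\in D_{J_{n+1}}$.

By induction, every solution satisfies $Y_{t_0}=\lim_ny_{J_n}$ on $\G$. This limit is a Borel function of $U_{t_0}$. So the law of $(V_{t_0},X_{t_0})$ charges a graph, and it is not absolutely continuous.

\paragraph{Third step: two solutions.} Consider the condition
\begin{equation}\label{bit}
\Big|Y_{t_0+h'_n}-y_{J_n}\mp\frac{r_n}4e_{n-1}\Big|\le\frac{r_n}{16}.
\end{equation}
On $\G$, if it holds at level $n+1$, then it holds at level $n$ with the same sign. Indeed, during the $n$-th window the term $U_t-v_{J_n}$ moves $Y$ by at most $\mu_nh'_n=r_{n+2}\le r_{n+1}/16$. The shear does not move $Y\cdot e_n$. So the argument of $\Pi$ stays in $\pm[1/8,3/8]+\Z$, and the shear moves $Y$ by $\pm r_ne_{n-1}/4$. The starting point is within $2^{-n}r_n$ of $y_{J_n}$. Thus $Y$ stays in $D_{J_n}$, and the final error is at most $2^{-n}r_n+r_{n+2}\le r_n/16$.

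We now define $X^{N,\pm}$. Solve the equation up to time $t_0-h_N$, and keep $Y$ constant until time $t_0+h'_N$. If $Y$ lies in $D_J$ for a cell $J$ of level $N$, let it then jump to $y_J\pm r_Ne_{N-1}/4$. After that, solve the equation again.

These processes are adapted, and they satisfy the equation up to errors that tend to $0$ uniformly in time. On $\G$, condition \eqref{bit} holds at level $N$, and hence at level $n_1$. By Lemma \ref{l:lim}, there are two weak solutions with
\[
\pm Y^\pm_{t_0+h'_{n_1}}\cdot e_{n_1-1}\ge r_{n_1}/8\qquad\text{almost surely on }\G .
\]
Since $\Pb(\G)>0$, their laws are different. \qed

\end{document}
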